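\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[top=3cm,bottom=3cm,left=2cm,right=2cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Acal}{\mathcal{A}}
\newcommand{\Bcal}{\mathcal{B}}
\newcommand{\Dcal}{\mathcal{D}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Hcal}{\mathcal{H}}
\newcommand{\Ical}{\mathcal{I}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,{\rm d}}

\title{Potential theory and non-abelian extensions}
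\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study extensions of Gibbs-Markov maps by arbitrary countable groups, and prove for them the estimates on which the potential theory of random walks rests.

Volume growth $r^D$ forces return probabilities to be $O(n^{-D/2})$, so that recurrent extensions exist only for groups of at most quadratic growth. For nilpotent groups we obtain a local limit theorem and the asymptotics of hitting probabilities. As an application, on a closed manifold of variable negative curvature, the number of closed geodesics of length at most $L$ which stay closed in a regular cover of polynomial growth $D$ is asymptotic to $c\,e^{hL}/L^{1+D/2}$.

There are three ingredients: an energy inequality for transfer operators twisted by a unitary representation, Nash's inequality, and a central limit theorem proved with correctors.
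\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

Let $(A,\mu,T)$ be a hyperbolic dynamical system, $G$ a countable group and $F:A\to G$ a jump function. The extension
\[
\widetilde T(x,g):=(Tx,gF(x))
\]
is a deterministic counterpart of a random walk on $G$. Its position after $n$ steps is $F_n:=F\cdot F\circ T\cdots F\circ T^{n-1}$. Thomine~\cite{Th}, following joint work with P\`ene~\cite{PT}, set out to transfer probabilistic potential theory to such systems. For recurrent extensions of Gibbs-Markov maps by $\Z$ and $\Z^2$, he computed the asymptotic transition probabilities between distant sites. His computation, like the local limit theorems of~\cite{GH,AD}, goes through the Fourier transform and the perturbation of a leading eigenvalue. It therefore needs $G$ to be abelian.

For random walks this restriction disappeared long ago. Varopoulos showed that volume growth governs return probabilities, and thereby identified the recurrent groups~\cite{VSC}. Alexopoulos proved the local limit theorem on groups of polynomial growth~\cite{Al}. See also~\cite{Is} for Markov chains on nilpotent covering graphs and~\cite{BB} for Lie groups.

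Much less is known for dynamical systems. Amenability decides whether return probabilities decay exponentially~\cite{St,DS21}, it is necessary for recurrence~\cite{Ja}, and amenable extensions satisfy ratio limit theorems~\cite{DS24}. Gomez and Terhesiu~\cite{GT} have recently treated extensions by groups of dihedral type, which are virtually abelian. We know of no local limit theorem for general Gibbs measures and a group of polynomial growth which is not virtually abelian.

Our first result holds for all groups and needs neither moments nor symmetry. The terms are defined in Section~\ref{sec:setting}.

\begin{theorem}\label{thm:growth}
Consider a Markov extension of a Gibbs-Markov map by a countable group $G$.
\begin{enumerate}
\item If the extension is mixing, and a finite set $S\subset G$ satisfies $|S^r|\ge cr^D$ for some $c,D>0$ and all $r\geq 1$, then $\sup_g\mu(F_n=g)=O(n^{-D/2})$.
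\item If the extension is irreducible and recurrent, then every finitely generated subgroup of $G$ is virtually $\Z^d$ with $d\le2$.
\end{enumerate}
\end{theorem}

For abelian covers the threshold $d=2$ goes back to Rees~\cite{Re} and Guivarc'h~\cite{Gu}. For finite alphabets, the second statement can also be approached by combining Varopoulos' theorem with Lalley's regenerative representation~\cite{La86}.

Now let $\Gamma$ be an infinite, finitely generated, torsion-free nilpotent group, with growth degree $D$. It is a lattice in a nilpotent Lie group $N$, which carries dilations $\delta_\eps$ and a limiting group law $\circ$. Our main theorem shows that the bound above is attained.

\begin{theorem}[Local limit theorem]\label{thm:llt}
Consider a mixing Markov extension of a Gibbs-Markov map by $\Gamma$. Assume that $F$ is centred and has moments of all orders. Then there is a hypoelliptic diffusion on $(N,\circ)$, with smooth positive densities $p_t$, such that
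\[
\lim_{n\to\infty}\ \sup_{g\in\Gamma}\left|n^{D/2}\mu(F_n=g)-p_1(\delta_{1/\sqrt n}\,g)\right|=0 .
\]
\end{theorem}

Theorem~\ref{thm:full} is a stronger version which also localizes a Birkhoff sum. Remark~\ref{rem:virtual} covers all groups of polynomial growth.

We can then return to hitting probabilities. If $D\le2$, then $\Gamma$ is $\Z$ or $\Z^2$, the cases treated in~\cite{Th}. In all other cases the answer is given by the Green function $\mathfrak g(z):=\int_0^\infty p_t(z)\dd t$.

\begin{theorem}\label{thm:hitting}
Under the assumptions of Theorem~\ref{thm:llt}, let $D\ge3$. Let $I$ be finite, $\sigma:I\to N$ injective, and $\sigma_t:I\to\Gamma$ such that $\delta_{1/t}\sigma_t(i)\to\sigma(i)$ as $t\to\infty$. Let $P_{t,ij}$ be the measure of the set of $x$ such that the orbit of $(x,\sigma_t(i))$ comes back to $A\times\sigma_t(I)$, and does so first in $A\times\{\sigma_t(j)\}$. Set $\gamma:=\mu(F_n\ne e\text{ for all }n\ge1)$. Then $\gamma>0$, $P_{t,ii}\to1-\gamma$, and
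\[
P_{t,ij}\sim\gamma^2\,t^{2-D}\,\mathfrak g\big(\sigma(i)^{-1}\circ\sigma(j)\big)\qquad(i\ne j).
\]
\end{theorem}

The same estimates solve a counting problem in geometry.

\begin{theorem}\label{thm:geodesics}
Let $M$ be a closed connected manifold of negative sectional curvature, whose geodesic flow has topological entropy $h$. Consider a connected regular cover of $M$ with infinite deck group $G$. Let $\pi(L)$ be the number of primitive oriented closed geodesics of length at most $L$ whose lifts are closed.
\begin{enumerate}
\item If $G$ has polynomial growth of degree $D$, then for some $c>0$
\[
\pi(L)\sim c\,\frac{e^{hL}}{L^{1+D/2}} .
\]
If $G$ is nilpotent and torsion-free, the same asymptotics hold for the geodesics whose Frobenius class is any given central element.
\item Otherwise, $\pi(L)=O(e^{hL}L^{-K})$ for every $K$.
\end{enumerate}
\end{theorem}

The abelian case is due to Phillips and Sarnak~\cite{PS}, Katsuda and Sunada~\cite{KS}, Lalley~\cite{La89} and Pollicott~\cite{Po}. For amenable $G$, the exponential rate was found by Dougall and Sharp~\cite{DS16}. Katsuda~\cite{Ka} has studied nilpotent covers of hyperbolic surfaces by representation theory, and has conjectured asymptotics of this form for Anosov flows. To our knowledge the case of variable curvature was open. We do not treat non-central classes.

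Section~\ref{sec:setting} presents the setting and the strategy. Section~\ref{sec:energy} proves the energy inequality, and Section~\ref{sec:pointwise} deduces Theorem~\ref{thm:growth} from it. Theorems~\ref{thm:llt}, \ref{thm:hitting} and~\ref{thm:geodesics} are proved in Sections~\ref{sec:nilpotent}, \ref{sec:hitting} and~\ref{sec:geodesics}. An appendix collects the facts we use about Gibbs-Markov maps.

\section{Setting and strategy}\label{sec:setting}

\subsection{The case of random walks}\label{subsec:rw}

Let $\nu$ be a probability measure on $G$ which charges $e$ and a finite generating set, and let $k_n:=\nu^{*n}$. The classical argument~\cite{VSC,HSC} has three steps.
\begin{itemize}
\item Convolution dissipates energy: $\|u\|_2^2-\|u*\nu\|_2^2\ge c\|\nabla u\|_2^2$. Hence $\sum_{j\ge n}\|\nabla k_j\|_2^2\le C\|k_n\|_2^2$.
\item Nash's inequality turns this into $\|k_n\|_2=O(n^{-D/4})$.
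\item The identity $k_n=k_{n-j}*k_j$, with a suitable $j$, gives $\|k_n\|_\infty=O(n^{-D/2})$ and $\|\nabla k_n\|_\infty=O(n^{-(D+1)/2})$.
\end{itemize}
The gradient bound says that $k_n$ is nearly constant at scales smaller than $\sqrt n$. A central limit theorem then implies a local one.

\subsection{Extensions of Gibbs-Markov maps}

Let $\alpha$ be a countable alphabet, $A\subset\alpha^\N$ an irreducible Markov shift, and $T$ the shift map. Fix $\theta\in(0,1)$ and set $d(x,x'):=\theta^{\min\{k:\,x_k\ne x'_k\}}$, so that $A$ has diameter at most $1$. All words are understood to be admissible, and $[w]$ is the cylinder defined by $w$.

\begin{definition}[Gibbs-Markov maps]
Let $\mu$ be a $T$-invariant probability measure of full support, and $J:=\dd\mu/\dd(\mu\circ T)$. The system is \emph{Gibbs-Markov} if $\inf_a\mu(T[a])>0$ and
\[
|\log J(ax)-\log J(ax')|\le Cd(x,x')\qquad(a\in\alpha,\ x,x'\in T[a]).
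\]
\end{definition}

Put $J_n:=\prod_{k<n}J\circ T^k$. The transfer operator is $\Lcal f(x)=\sum_{Ty=x}J(y)f(y)$, and $\Lcal\one=\one$. For a word $w$ of length $n$ we have (Lemma~\ref{lem:gm})
\begin{gather}
C^{-1}\mu[w]\le J_n(wx)\le C\mu[w],\qquad \left|\frac{J_n(wx')}{J_n(wx)}-1\right|\le Cd(x,x'),\label{eq:gibbs}\\
C^{-1}\mu[w]\mu[w']\le\mu[ww']\le C\mu[w]\mu[w'].\label{eq:quasi}
\end{gather}

The extension is \emph{Markov} if $F(x)$ depends only on $x_0$. The \emph{value} of a word is then $F(w):=F(w_0)\cdots F(w_{n-1})$. The extension is \emph{irreducible} if there is a word with any prescribed first letter, last letter and value. It is \emph{recurrent} if it is conservative for the product of $\mu$ and the counting measure. An ergodic and recurrent extension is irreducible.

\begin{hypothesis}[Mixing]\label{hyp:mixing}
For all $a,b\in\alpha$ and $g\in G$, and all large enough $n$, some word of length $n$ begins with $a$, ends with $b$ and has value $g$.
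\end{hypothesis}

This is what \emph{mixing} means in this article. It also lets us prescribe an arbitrary prefix and suffix.

To deal with flows we carry along a bounded Lipschitz function $\tau:A\to\R$, called the \emph{roof}. Its Birkhoff sums $\tau_n$ satisfy $|\tau_n(wx)-\tau_n(wx')|\le Cd(x,x')$ when $w$ has length $n$.

\begin{hypothesis}[Non-lattice roof]\label{hyp:roof}
For every $s\ne0$ there are $n\ge1$ and two fixed points $x,x'$ of $T^n$ such that $F_n(x)=F_n(x')=e$ and $e^{is\tau_n(x)}\ne e^{is\tau_n(x')}$.
\end{hypothesis}

Whenever a roof is present, we assume Hypothesis~\ref{hyp:roof}, and the frequency $s$ ranges over an arbitrary fixed interval $[-s_0,s_0]$. When there is no roof, $\tau=0$ and $s=0$. Constants may depend on $s_0$ but not on $s$.

\subsection{Nilpotent groups}

The following facts can be found in~\cite{Br}. The group $\Gamma$ is a cocompact lattice in a simply connected nilpotent Lie group $N$, which we identify with its Lie algebra by the exponential map. Choose a complement $N_i$ of the $(i+1)$-th term of the lower central series inside the $i$-th. For $z=\sum z^{(i)}$ with $z^{(i)}\in N_i$, set
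\[
\delta_\eps z:=\sum_i\eps^iz^{(i)},\qquad\|z\|:=\max_i|z^{(i)}|^{1/i},\qquad D:=\sum_ii\dim N_i .
\]
Here $|\cdot|$ is a Euclidean norm. The word length of $g\in\Gamma$ is comparable to $\|g\|$, balls in $\Gamma$ have cardinality comparable to $r^D$, and $\|zz'\|\le C(1+\|z\|+\|z'\|)$.

The product $z\cdot_\eps z':=\delta_\eps(\delta_{1/\eps}z\,\delta_{1/\eps}z')$ is polynomial in $(z,z',\eps)$. At $\eps=0$ it gives the law $\circ$, for which the dilations are automorphisms and $N_1$ generates the Lie algebra. Lebesgue measure is a Haar measure for all these laws. We normalize it so that $\Gamma$ has covolume $1$. Then, for continuous compactly supported $\omega$,
\begin{equation}\label{eq:riemann}
\lim_{\eps\to0}\eps^D\sum_{g\in\Gamma}\omega(\delta_\eps g)=\int_N\omega .
\end{equation}

\begin{hypothesis}[Centring and moments]\label{hyp:centred}
The function $\|F\|$ has moments of all orders, and $\int F^{(1)}\dd\mu=0$.
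\end{hypothesis}

\subsection{Strategy}

Two steps of Subsection~\ref{subsec:rw} break down for a dynamical system. First, the $L^2$ norm need not dissipate the energy of a function which oscillates on small cylinders. Second, the law of $F_n$ is not a convolution power.

We overcome the first difficulty by including the Lipschitz constant in the energy. The dissipation controls this energy up to a small multiple of the Lipschitz constant, and a Lasota-Yorke inequality absorbs the remainder. The important point is that this inequality involves only seminorms which vanish on invariant vectors. For the second difficulty, we expand a Lipschitz function along cylinders, which writes the kernel as a rapidly convergent sum of convolutions.

Transfer operators with values in $\ell^2(G)$ were used by Stadlbauer~\cite{St} to detect a spectral gap. Here we use them quantitatively when there is no gap.

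\section{From dissipation to energy}\label{sec:energy}

In this section we assume Hypothesis~\ref{hyp:mixing}. Let $\Hcal$ be a Hilbert space and $(R_g)_{g\in G}$ unitary operators on it with $R_hR_g=R_{gh}$. Let $\Bcal$ be the space of Lipschitz functions $f:A\to\Hcal$. We write $[f]$ for the Lipschitz constant, $\|f\|_\Bcal:=\sup\|f\|+[f]$, and $\bar f:=\int f\dd\mu$. The twisted transfer operator and its powers are
\[
\Lcal_s^nf(x):=\sum_{T^ny=x}J_n(y)U_n(y)f(y),\qquad U_n(y):=e^{is\tau_n(y)}R_{F_n(y)} .
\]
Fix a finite symmetric set $S\ni e$ and put $\|\nabla v\|:=\max_{g\in S}\|R_gv-v\|$. The \emph{energy} of $f$ is
\[
\Ecal(f):=[f]^2+\|\nabla\bar f\|^2+s^2\|\bar f\|^2 .
\]
Our goal is the following inequality.

\begin{proposition}[Energy inequality]\label{prop:energy}
There is $C$ such that, for all $f\in\Bcal$ and $|s|\le s_0$,
\[
\sum_{n\ge0}\Ecal(\Lcal_s^nf)\le C\|f\|_\Bcal^2\qquad\text{and}\qquad\sup_n\|\Lcal_s^nf\|_\Bcal\le C\|f\|_\Bcal .
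\]
\end{proposition}

\subsection{What the dissipation controls}

Let $\Dcal_n(f):=\|f\|_{L^2}^2-\|\Lcal_s^nf\|_{L^2}^2$. Since $\mu$ is invariant and the $U_n$ are unitary, $\Dcal_n(f)$ is an integrated variance:
\begin{equation}\label{eq:variance}
\Dcal_n(f)=\frac12\int\sum_{T^ny=T^ny'=x}J_n(y)J_n(y')\,\|U_n(y)f(y)-U_n(y')f(y')\|^2\dd\mu(x).
\end{equation}
In particular $\Lcal_s$ contracts $L^2$, and $\Dcal_n(f)$ is nondecreasing in $n$.

\begin{definition}[Controlled seminorms]
A seminorm $q$ on $\Bcal$, possibly depending on $s$, is \emph{controlled} if for every $\eta>0$ there are $n$ and $C$ such that
\[
q(f)\le\eta[f]+C\Dcal_n(f)^{1/2}\qquad(f\in\Bcal,\ |s|\le s_0).
\]
\end{definition}

Finite sums and constant multiples of controlled seminorms are controlled.

\begin{lemma}\label{lem:controlled}
For any $y,y'\in A$ and $g\in G$, the following seminorms are controlled:
\[
\begin{array}{ll}
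\text{(a) }\ |s|\,\|f(y)\|, & \text{(b) }\ \|R_gf(y)-f(y')\|,\\[4pt]
\text{(c) }\ \int\|f(x)-f(y)\|\dd\mu(x),\qquad & \text{(d) }\ \int\|R_{F(x)}f(y)-f(y)\|\dd\mu(x).
\end{array}
\]
\end{lemma}

\begin{proof}
Let $w,w'$ be words with the same length $n$ and the same last letter. Assume that they begin with the first $m$ letters of $y$ and $y'$ respectively. Keep only the pair $(wx,w'x)$ in~\eqref{eq:variance}, and use~\eqref{eq:gibbs}. We find a point $x$ such that
\begin{equation}\label{eq:pair}
\|U_n(wx)f(y)-U_n(w'x)f(y')\|\le2\theta^m[f]+C_{w,w'}\Dcal_n(f)^{1/2}.
\end{equation}

\smallskip\noindent\textbf{(a)} We may assume that there is a roof. Call \emph{period difference} a number $\beta=\tau_k(u^\infty)-\tau_k(u'^\infty)$, where $u,u'$ are periodic words of the same length $k$ and of value $e$. By Hypothesis~\ref{hyp:roof} there is a nonzero period difference, and it satisfies $|e^{is\beta}-1|\ge c|s|$ for small $s$. The other values of $s$ are handled by the same hypothesis and compactness. So there are finitely many period differences $\beta_j$ with
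\[
\max_j|e^{is\beta_j}-1|\ge c|s|\qquad(|s|\le s_0).
\]
For each of the corresponding pairs $(u,u')$, set
\[
w:=b\,u^{K+1}\,b'\,u'^K,\qquad w':=b\,u^K\,b'\,u'^{K+1},
\]
where $b$ begins with the first $m$ letters of $y$, and $b,b'$ make the concatenations admissible. These two words have the same length $n$ and the same value. Comparing the Birkhoff sums block by block gives $\tau_n(wx)-\tau_n(w'x)=\beta_j+O(\theta^K)$, uniformly in $b$, $b'$ and $x$. Fix $K$ so that this error is at most $c/2$. Then~\eqref{eq:pair}, with $y'=y$ and the best $j$, gives
\[
\tfrac c2|s|\,\|f(y)\|\le2\theta^m[f]+C_m\Dcal_{n_m}(f)^{1/2}.
\]
The constant $c$ does not depend on $m$, which proves (a).

\smallskip\noindent\textbf{(b)} By Hypothesis~\ref{hyp:mixing} we can choose $w,w'$ in~\eqref{eq:pair} with values $g$ and $e$. Removing the phases costs at most $2n\|\tau\|_\infty|s|\,\|f(y)\|$. Once $m$ and the words are fixed, this is controlled by (a).

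\smallskip\noindent\textbf{(c)} Choose finitely many cylinders of length $m$ with total measure at least $1-\theta^m$, and a point $y_i$ in each. The integral is at most $2\theta^m[f]+\max_i\|f(y_i)-f(y)\|$, and (b) applies.

\smallskip\noindent\textbf{(d)} By Lemma~\ref{lem:gm} there is a finite set $B\subset\alpha$ such that each letter $a$ can be preceded by some $a^-\in B$ and followed by some $a^+\in B$. For $b\in B$, choose two words of value $e$:
\begin{itemize}
\item a word $u_b$ which begins with the first $m$ letters of $y$ and ends with $b$;
\item a word $u'_b$ which begins with $b$ and ends with a fixed letter $a_*$.
\end{itemize}
We take all these words of the same large length. The words $w_a:=u_{a^-}\,a\,u'_{a^+}$ are distinct, have a common length $n$ and have value $F(a)$. By~\eqref{eq:quasi}, $\mu[w_a]\ge c_m\mu[a]$. Let $w'$ be a word of length $n$ and value $e$, with the same first $m$ letters and the same last letter.

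Keep the pairs $(w_ax,w'x)$, $a\in\alpha$, in~\eqref{eq:variance}. We find $x\in T[a_*]$ such that
\[
\sum_a\mu[a]\,\|U_n(w_ax)f(w_ax)-U_n(w'x)f(w'x)\|^2\le C_m\Dcal_n(f).
\]
By the Cauchy-Schwarz inequality, the seminorm (d) is then at most
\[
2\theta^m[f]+C_m\Dcal_n(f)^{1/2}+2n\|\tau\|_\infty|s|\,\|f(y)\|.
\]
We conclude with (a).
\end{proof}

\subsection{A Lasota-Yorke inequality for seminorms}

Fix $y\in A$, and let $\Ical$ be the sum of the seminorms (a), (c) and (d).

\begin{lemma}\label{lem:ly}
There is $C_1$ such that $[\Lcal_s^nf]\le C_1\theta^n[f]+C_1n\,\Ical(f)$ for all $n\ge1$.
\end{lemma}

\begin{proof}
Put $v:=f(y)$. Sums below are over the words $w$ of length $n$ which can precede $x$. Define
\[
\rho(x):=\sum_wJ_n(wx)\big(\|U_n(wx)f(wx)-v\|+\|f(wx)-v\|\big).
\]
We have
\[
\|U_n(wx)f(wx)-v\|\le\|f(wx)-v\|+\sum_{k<n}\|R_{F(w_k)}v-v\|+n\|\tau\|_\infty|s|\,\|v\| .
\]
Moreover $\|f(wx)-v\|$ exceeds the average of $\|f-v\|$ on $[w]$ by at most $\theta^n[f]$. By~\eqref{eq:gibbs} and the invariance of $\mu$, it follows that $\rho(x)\le C\theta^n[f]+Cn\Ical(f)$ for all $x$.

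If $x_0\ne x'_0$, then $d(x,x')=1$ and $\|\Lcal_s^nf(x)-\Lcal_s^nf(x')\|\le\rho(x)+\rho(x')$.

If $x_0=x_0'$, the same words precede $x$ and $x'$. Since both families of weights have sum $1$,
\begin{align*}
\Lcal_s^nf(x)-\Lcal_s^nf(x')={}&\sum_w\big(J_n(wx)-J_n(wx')\big)\big(U_n(wx)f(wx)-v\big)\\
&+\sum_wJ_n(wx')\big(U_n(wx)f(wx)-U_n(wx')f(wx')\big).
\end{align*}
The first sum has norm at most $Cd(x,x')\rho(x)$. In the second, each difference has norm at most $d(x,x')\big(\theta^n[f]+C|s|\,\|f(wx)\|\big)$. The second sum is therefore bounded by $Cd(x,x')\big(\theta^n[f]+|s|\,\|v\|+\rho(x)\big)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:energy}]
Choose $m$ with $C_1\theta^m\le1/4$. Since $\Ical$ is controlled, there are $m'$ and $C$ such that
\[
[\Lcal_s^mf]\le\tfrac12[f]+C\Dcal_{m'}(f)^{1/2}.
\]
Write $f_n:=\Lcal_s^nf$. Then $[f_{n+m}]^2\le\frac12[f_n]^2+C\Dcal_{m'}(f_n)$. The dissipations telescope:
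\[
\sum_n\Dcal_{m'}(f_n)\le m'\|f\|_{L^2}^2 .
\]
By Lemma~\ref{lem:ly}, $[f_n]\le C\|f\|_\Bcal$ for $n<m$. Summing over $n$ up to any finite bound, and absorbing the factor $\frac12$, gives $\sum_n[f_n]^2\le C\|f\|_\Bcal^2$.

By (a), (b) and (c), the seminorms $\|\nabla\bar f\|$ and $|s|\,\|\bar f\|$ are controlled. Their squares along $(f_n)$ are thus summable with the same bound. The second claim follows from the first, since $\Lcal_s$ contracts the supremum norm.
\end{proof}

\begin{remark}
Take $G=\Z^d$ and $R_g=e^{i\langle\xi,g\rangle}$. The constant in Proposition~\ref{prop:energy} does not depend on the representation. Applied to the leading eigenfunction, it gives $1-|\lambda_\xi|\ge c|\xi|^2$ near $0$, with no moment assumption. For mixing extensions this is the lower bound conjectured in~\cite[Section~5]{Th}.
\end{remark}

\section{From energy to pointwise bounds}\label{sec:pointwise}

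We now take $\Hcal=\ell^2(G)$ and $R_hu(g):=u(gh^{-1})$. We assume Hypothesis~\ref{hyp:mixing}, and that $|S^r|\ge cr^D$ for all $r\ge 1$. For a Lipschitz function $\varphi:A\to\R$, set
\[
K_{n,s}(x,g):=\big(\Lcal_s^n(\varphi\one_e)(x)\big)(g)=\sum_{T^ny=x}J_n(y)\,\varphi(y)\,e^{is\tau_n(y)}\one_{\{F_n(y)=g\}} .
\]

\begin{proposition}\label{prop:kernel}
There are $C,c>0$ such that, for all $n\ge1$, $|s|\le s_0$, $x\in A$, $g\in G$ and $h\in S$,
\[
|K_{n,s}(x,g)|\le\frac{Ce^{-cns^2}}{n^{D/2}},\qquad|K_{n,s}(x,gh)-K_{n,s}(x,g)|\le\frac{Ce^{-cns^2}}{n^{(D+1)/2}} .
\]
\end{proposition}

\subsection{Decay in $\ell^2$}

Say that $f\in\Bcal$ is \emph{normalized} if $\|f\|_\Bcal\le1$ and $\sup_x\|f(x)\|_{\ell^1}\le1$.

\begin{lemma}\label{lem:l2}
If $f$ is normalized and $f_n:=\Lcal_s^nf$, then for $n\ge1$
\[
\|f_n\|_\Bcal^2+\sum_{k\ge n}\Ecal(f_k)\le Cn^{-D/2}e^{-cns^2}.
\]
\end{lemma}

\begin{proof}
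We recall the proof of Nash's inequality from~\cite{CS}. Let $\|u\|_{\ell^1}\le1$, and let $u_r$ be the average of $R_gu$ over $g\in S^r$. Then $\|u-u_r\|\le r\|\nabla u\|$ and $\|u_r\|\le|S^r|^{-1/2}$. Taking $r$ of order $\|u\|^{-2/D}$ gives $\|u\|^{1+2/D}\le C\|\nabla u\|$.

This applies to $\bar f_k$, because $\Lcal_s$ contracts $\sup_x\|f(x)\|_{\ell^1}$. We also have $\|f_k\|_\Bcal\le\|\bar f_k\|+2[f_k]$, and $[f_k]$ is bounded. Hence
\[
\|f_k\|_\Bcal^{2+4/D}\le C\Ecal(f_k),\qquad s^2\|f_k\|_\Bcal^2\le C\Ecal(f_k).
\]
Apply Proposition~\ref{prop:energy} to $f_n$, and use $\|f_{n+m}\|_\Bcal\le C\|f_k\|_\Bcal$ for $k\le n+m$. We obtain
\[
m\|f_{n+m}\|_\Bcal^{2+4/D}\le C\|f_n\|_\Bcal^2,\qquad ms^2\|f_{n+m}\|_\Bcal^2\le C\|f_n\|_\Bcal^2 .
\]
With $a_n:=n^{D/2}\|f_n\|_\Bcal^2$, the first inequality for $m=n$ reads $a_{2n}^{1+2/D}\le Ca_n$. So $a_n$ is bounded along the powers of $2$, and hence everywhere.

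By the second inequality, the norm is halved after $O(s^{-2})$ steps. Thus $\|f_{n+m}\|_\Bcal\le Ce^{-cms^2}\|f_n\|_\Bcal$. Using the first estimate up to time $n/2$ and the second afterwards bounds $\|f_n\|_\Bcal^2$. The sum of the energies is bounded by Proposition~\ref{prop:energy}.
\end{proof}

\subsection{Decay in $\ell^\infty$}

\begin{proof}[Proof of Proposition~\ref{prop:kernel}]
We may assume that $\varphi\one_e$ is normalized and that $n$ is large. Put $\eta_n:=n^{-D/4}e^{-cns^2}$, where $c>0$ may decrease from line to line. Let $m:=\lfloor n/6\rfloor$, let $j\in[n/3,2n/3]$, and set $f:=\Lcal_s^{n-j}(\varphi\one_e)$. By Lemma~\ref{lem:l2}, $\|f\|_\Bcal\le C\eta_n$.

Pick a point $y_w$ in each cylinder $[w]$, including $[\emptyset]=A$. Set $u_\emptyset:=f(y_\emptyset)$ and $u_w:=f(y_w)-f(y_{w^-})$, where $w^-$ is $w$ without its last letter. Then
\[
f=\sum_{|w|\le m}\one_{[w]}u_w+r,\qquad\|u_w\|\le C\theta^{|w|}\eta_n,\qquad\sup\|r\|\le C\theta^m .
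\]
Left convolution commutes with the operators $R_g$. So, with $k^w_j:=\Lcal_s^j(\one_{[w]}\one_e)$,
\begin{equation}\label{eq:convolutions}
K_{n,s}(x,\cdot)=\sum_{|w|\le m}u_w*k^w_j(x)+O(\theta^m),
\end{equation}
where the error is measured in $\ell^2(G)$. If $c$ is small, $\theta^m\le Cn^{-1/2}\eta_n^2$.

By~\eqref{eq:gibbs}, $k^w_{|w|}$ is $C\mu[w]$ times a normalized function. Since $j-|w|\ge n/6$, Lemma~\ref{lem:l2} gives
\[
\|k^w_j\|_\Bcal\le C\mu[w]\eta_n,\qquad\sum_{j\ge n/3}\Ecal(k_j^w)\le C\mu[w]^2\eta_n^2 .
\]
Now use $\|u*k\|_\infty\le\|u\|\,\|k\|$ and $\sum_{|w|=\ell}\mu[w]=1$ in~\eqref{eq:convolutions}. This yields $|K_{n,s}|\le C\eta_n^2$, the first bound.

For the second, note that $R_h(u*k)=u*R_hk$ and $\|\nabla k_j^w(x)\|\le C\Ecal(k_j^w)^{1/2}$. For each $j$, the difference to be estimated is therefore at most
\[
C\eta_n\sum_{|w|\le m}\theta^{|w|}\Ecal(k_j^w)^{1/2}+C\theta^m .
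\]
Average this over $j\in[n/3,2n/3]$. By the Cauchy-Schwarz inequality, the average of $\Ecal(k_j^w)^{1/2}$ is at most $C\mu[w]n^{-1/2}\eta_n$. This gives the bound $Cn^{-1/2}\eta_n^2$.
\end{proof}

\begin{corollary}\label{cor:flat}
Assume that there is a roof. Let $\varphi,\psi$ be Lipschitz, let $\chi\in L^1(\R)$ be continuous with compactly supported Fourier transform, and set
\[
u_n(g,t):=\int\varphi\cdot\psi\circ T^n\cdot\one_{\{F_n=g\}}\,\chi(\tau_n-t)\dd\mu .
\]
Then $|u_n|\le Cn^{-(D+1)/2}$, and $|u_n(gh,t)-u_n(g,t)|+|\partial_tu_n(g,t)|\le Cn^{-(D+2)/2}$ for $h\in S$. In particular,
\begin{equation}\label{eq:box}
\sup_{g,t}\mu(F_n=g,\ |\tau_n-t|\le1)\le Cn^{-(D+1)/2}.
\end{equation}
\end{corollary}

\begin{proof}
Fourier inversion gives
\[
u_n(g,t)=\frac1{2\pi}\iint\widehat\chi(s)e^{-ist}\psi(x)K_{n,s}(x,g)\dd\mu(x)\dd s .
\]
Integrate the bounds of Proposition~\ref{prop:kernel} in $s$. For~\eqref{eq:box}, take $\chi\ge\one_{[-1,1]}$.
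\end{proof}

\subsection{Recurrent extensions}

\begin{proof}[Proof of Theorem~\ref{thm:growth}]
Enlarge $S$ so that it is symmetric and contains $e$. The first statement is then Proposition~\ref{prop:kernel} with $s=0$ and $\varphi=1$.

For the second, suppose that $G$ has a finitely generated subgroup which is not virtually $\Z^d$ with $d\le 2$. By Gromov's theorem, in the form given in~\cite{DW}, and the formula for $D$, this subgroup has at least cubic growth. The same holds for its subgroups of finite index.

Induce $T$ on a cylinder $[a]$. We get a Gibbs-Markov map on a full shift, and by irreducibility every element of $G$ is the value of a word in the new alphabet. Let $q$ be the greatest common divisor of the lengths of the words of value $e$.

If two words have the same value, their lengths are congruent modulo $q$, as one sees by appending a word with the inverse value. Length modulo $q$ thus defines a homomorphism $G\to\Z/q\Z$. Let $G_0$ be its kernel. There are words of value $e$ whose length is any large multiple of $q$. So the $q$-th power of the induced map defines a mixing extension by $G_0$.

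By the first statement with $D=3$, the return probabilities of this extension are summable. By the Borel-Cantelli lemma, almost every point of $[a]\times\{e\}$ comes back to this set only finitely often. Hence the extension is not recurrent.
\end{proof}

\section{The nilpotent case}\label{sec:nilpotent}

In this section $G=\Gamma$, and we assume Hypotheses~\ref{hyp:mixing} and~\ref{hyp:centred}. If there is no roof, put $N':=N$, $\Phi:=F$ and $D':=D$. If there is one, put $\bar\tau:=\int\tau\dd\mu$ and
\[
N':=N\times\R,\qquad\Phi:=(F,\tau-\bar\tau),\qquad D':=D+1,
\]
with the factor $\R$ added to the first layer. In both cases $b:=\Phi^{(1)}$ has mean zero. Let $\Phi_n:=\Phi\cdot\Phi\circ T\cdots\Phi\circ T^{n-1}$.

\subsection{The central limit theorem}

For random walks the next result is due to Cr\'epel and Raugi~\cite{CR}. We prove it by the method of perturbed test functions~\cite{PSV}.

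For $h\in N'$, let $X_h^\eps\zeta(z):=\frac{\rm d}{{\rm d}r}\zeta(rh\cdot_\eps z)|_{r=0}$, and $X_h:=X_h^0$. These vector fields are linear in $h$, and their coefficients are polynomial in $(z,\eps)$. By Lemma~\ref{lem:gap}, $\kappa:=\sum_{k\ge1}\Lcal^kb$ is a bounded Lipschitz function with $\Lcal(b+\kappa)=\kappa$. Define
\[
H(y):=\tfrac12X_{b(y)}^2+X_{b(y)}X_{\kappa(y)}+X_{\Phi^{(2)}(y)},\qquad\Acal:=\int H\dd\mu .
\]
In a basis of the first layer,
\[
\Acal=\tfrac12\sum_{i,j}\Sigma_{ij}X_iX_j+X_\beta .
\]
Here $\Sigma=\int(b\otimes b+b\otimes\kappa+\kappa\otimes b)\dd\mu$ is the Green-Kubo covariance matrix of $b$, which is nonnegative. The vector $\beta$ lies in the second layer.

Let $\nu_t$ be the law at time $t$ of the diffusion generated by $\Acal$ and started at $0$. Its coordinates are iterated stochastic integrals, so it has moments of all orders. Since $\Acal$ is homogeneous of degree $2$, $\nu_t$ is the image of $\nu_1$ under $\delta_{\sqrt t}$.

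\begin{proposition}\label{prop:clt}
Let $\varphi,\psi$ be Lipschitz on $A$ and $\zeta$ bounded and continuous on $N'$. Then
\[
\lim_{n\to\infty}\int\varphi\cdot\psi\circ T^n\cdot\zeta(\delta_{1/\sqrt n}\Phi_n)\dd\mu=\int\varphi\dd\mu\int\psi\dd\mu\int\zeta\dd\nu_1 .
\]
Moreover $\int\|\Phi_n\|^q\dd\mu\le C_qn^{q/2}$ for all $q\geq 1$.
\end{proposition}

\begin{proof}
Let $\eps:=n^{-1/2}$. Consider the Markov operator on functions on $A\times N'$ given by
\[
Pu(x,z):=\sum_{Ty=x}J(y)\,u\big(y,\delta_\eps\Phi(y)\cdot_\eps z\big).
\]
It satisfies $P^nu(x,0)=\sum_{T^ny=x}J_n(y)u(y,\delta_\eps\Phi_n(y))$.

\smallskip\noindent\textbf{Convergence.} It is enough to treat Schwartz functions $\zeta$. Taylor's formula along the one-parameter subgroup $r\mapsto r\delta_\eps h$ gives, uniformly in $z$,
\begin{equation}\label{eq:taylor}
\zeta(\delta_\eps h\cdot_\eps z)=\zeta(z)+\eps X^\eps_{h^{(1)}}\zeta(z)+\eps^2\big(\tfrac12X^2_{h^{(1)}}+X_{h^{(2)}}\big)\zeta(z)+O\big(\eps^3(1+|h|)^3\big).
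\end{equation}
By Lemma~\ref{lem:gap}, applied to each coefficient, $H':=\sum_{k\ge1}\Lcal^k(H-\Acal)$ is a differential operator whose coefficients are bounded in $x$. It satisfies $\Lcal(H+H')=H'+\Acal$. Set
\[
\zeta^\eps(x,z):=\zeta(z)+\eps X^\eps_{\kappa(x)}\zeta(z)+\eps^2H'(x)\zeta(z).
\]
Apply~\eqref{eq:taylor} to each of the three terms. The remainders are summable by~\eqref{eq:gibbs} and Hypothesis~\ref{hyp:centred}. We get
\[
P\zeta^\eps=\zeta+\eps X^\eps_{\Lcal(b+\kappa)}\zeta+\eps^2\Lcal(H+H')\zeta+O(\eps^3)=\zeta^\eps+\eps^2\Acal\zeta+O(\eps^3).
\]
The error is uniform in $(x,z)$ and bounded by a Schwartz seminorm of $\zeta$.

Let $\zeta_t(z):=\int\zeta(h\circ z)\dd\nu_t(h)$. This is a smooth curve in the Schwartz space, with $\partial_t\zeta_t=\Acal\zeta_t$. Therefore $P\zeta_t^\eps=\zeta^\eps_{t+1/n}+O(\eps^3)$ for $t\le1$. Since $P$ contracts the supremum norm,
\[
P^k\zeta=\zeta_{k/n}+O(\eps)\qquad(k\le n).
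\]
For fixed $k$ we also have $P^k(\varphi\zeta)=(\Lcal^k\varphi)\zeta+O_k(\eps)$, and $\Lcal^k\varphi\to\int\varphi\dd\mu$ uniformly as $k\to\infty$. Hence $P^n(\varphi\zeta)(x,0)\to\int\varphi\dd\mu\int\zeta\dd\nu_1$ uniformly in $x$. It remains to integrate against $\psi$.

\smallskip\noindent\textbf{Moments.} Take linear coordinates $z_j$ adapted to the layers, with degrees $d_j$. Let $q$ be a multiple of all the $d_j$, and set $V(z):=1+\sum_jz_j^{2q/d_j}$. Then $V$ is comparable to $1+\|z\|^{2q}$, and any monomial of weighted degree at most $2q$ is $O(V)$.

The $j$-th coordinate of $h\cdot_\eps z$ has weighted degree at most $d_j$ in $z$. Hence, for any polynomial $W$ of weighted degree at most $2q$,
\[
W(\delta_\eps h\cdot_\eps z)=W(z)+\eps X^\eps_{h^{(1)}}W(z)+O\big(\eps^2(1+|h|)^CV(z)\big),
\]
and $X^\eps_{h^{(1)}}W$ again has weighted degree at most $2q$. So, for small $\eps$, the function $u:=V+\eps X^\eps_\kappa V$ is comparable to $V$ and satisfies $Pu\le(1+C\eps^2)u$. Thus $P^nV(x,0)\le C$, which gives the moment of order $2q$.
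\end{proof}

\subsection{The local limit theorem}

For $a=(g,t)\in\Gamma\times\R$, let $m_n(a):=\mu(F_n=g,\ |\tau_n-n\bar\tau-t|\le1)$. If there is no roof, let $m_n(a):=\mu(F_n=a)$ for $a\in\Gamma$.

\begin{lemma}\label{lem:tail}
For every $q$, we have $m_n(a)\le C_qn^{-D'/2}(1+\|a\|/\sqrt n)^{-q}$. The measure $\nu_t$ has a smooth positive density $p'_t$ on $N'$.
\end{lemma}

\begin{proof}
For $q=0$ the bound is~\eqref{eq:box}, or Theorem~\ref{thm:growth} if there is no roof. For general $q$ we may assume that $\|a\|/\sqrt n$ is large.

Cut the word $x_0\cdots x_{n-1}$ in the middle. Each half determines its own factor of $\Phi_n$, up to a bounded error in the real coordinate. On the event defining $m_n(a)$, one of the two factors has norm at least $c\|a\|$. By Proposition~\ref{prop:clt}, this has probability $O((\sqrt n/\|a\|)^q)$. Given that half, the other half has a prescribed value in $\Gamma$, and its real coordinate lies in a prescribed bounded interval. By~\eqref{eq:quasi} and the case $q=0$, this costs a further factor $Cn^{-D'/2}$.

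By the case $q=0$, Proposition~\ref{prop:clt} and~\eqref{eq:riemann}, the measure $\nu_1$ has a bounded density. Its projection to the first layer is Gaussian with covariance $\Sigma$, so $\Sigma$ is positive definite. The second-order part of $\Acal$ is then a sum of squares of vector fields which generate the Lie algebra. H\"ormander's theorem gives smoothness, and Bony's maximum principle~\cite{Bon} gives positivity.
\end{proof}

If there is no roof, we write $p_t$ for $p'_t$.

\begin{theorem}\label{thm:full}
Let $\varphi,\psi$ be Lipschitz, and let $g_n\in\Gamma$ satisfy $\delta_{1/\sqrt n}g_n\to z$. Then
\[
n^{D/2}\int\varphi\cdot\psi\circ T^n\cdot\one_{\{F_n=g_n\}}\dd\mu\longrightarrow p_1(z)\int\varphi\dd\mu\int\psi\dd\mu .
\]
If there is a roof, $t_n/\sqrt n\to t$, and $\chi$ is continuous with compact support, then
\[
n^{(D+1)/2}\int\varphi\cdot\psi\circ T^n\cdot\one_{\{F_n=g_n\}}\,\chi(\tau_n-n\bar\tau-t_n)\dd\mu\longrightarrow p'_1(z,t)\int\varphi\dd\mu\int\psi\dd\mu\int_\R\chi .
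\]
\end{theorem}

\begin{proof}
We prove the second statement. The first is obtained by dropping the real coordinate and using Proposition~\ref{prop:kernel} in place of Corollary~\ref{cor:flat}.

We may take $\varphi,\psi\ge0$. The left-hand side is then the integral of $\chi$ against a positive measure. By~\cite[Theorem~10.7]{Bre}, it is enough to prove the convergence for continuous integrable $\chi$ with compactly supported Fourier transform. Take $S$ generating $\Gamma$, and let $u_n$ be as in Corollary~\ref{cor:flat}. Put $v_n(g,r):=u_n(g,n\bar\tau+r)$, $a_n:=(g_n,t_n)$ and $\eps:=n^{-1/2}$.

Let $\omega\ge0$ be continuous on $N'$, with integral $1$ and support in $\{\|\cdot\|\le\eta\}$. Consider the average
\[
Y_n:=\int_{\Gamma\times\R}v_n(a)\,\omega\big(\delta_\eps(a_n^{-1}a)\big)\dd a ,
\]
where $\dd a$ is the product of the counting and Lebesgue measures.

On the support of the integrand, $a_n^{-1}a$ has word length and real coordinate $O(\eta\sqrt n)$. Corollary~\ref{cor:flat} gives $v_n(a)=v_n(a_n)+O(\eta n^{-D'/2})$ there. By~\eqref{eq:riemann},
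\[
Y_n=n^{D'/2}v_n(a_n)+O(\eta)+o(1).
\]
On the other hand, by Fubini's theorem,
\[
Y_n=\int_\R\chi(r)\int\varphi\cdot\psi\circ T^n\cdot\omega\Big(\delta_\eps\big(a_n^{-1}\Phi_n\cdot(e,-r)\big)\Big)\dd\mu\dd r .
\]
The products $\cdot_\eps$ converge to $\circ$ locally uniformly. By Proposition~\ref{prop:clt} and dominated convergence,
\[
Y_n\longrightarrow\int\varphi\dd\mu\int\psi\dd\mu\int_\R\chi\ \int_{N'}\omega(z')\,p'_1\big((z,t)\circ z'\big)\dd z' .
\]
Let $\eta\to0$ and use the continuity of $p'_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:llt}]
Theorem~\ref{thm:full} gives uniform convergence on the sets $\{\|g\|\le K\sqrt n\}$. Together with Lemma~\ref{lem:tail}, it also gives $p_1(z)\le C_q(1+\|z\|)^{-q}$. So both terms are small outside these sets when $K$ is large.
\end{proof}

\begin{remark}[Groups of polynomial growth]\label{rem:virtual}
By Gromov's theorem, an infinite group $G$ of polynomial growth has a torsion-free nilpotent normal subgroup $\Gamma$ of finite index. Choose representatives $r(c)$ of the cosets, with $r(\Gamma)=e$. The finite extension $A\times G/\Gamma$ is Gibbs-Markov and carries the $\Gamma$-valued jump function
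\[
F'(x,c):=r(c)F(x)r(cF(x))^{-1}.
\]
If the $G$-extension is mixing, so is this one. Assume that $F'$ satisfies Hypothesis~\ref{hyp:centred}. Apply Theorem~\ref{thm:full} to the indicators of the initial and final cosets. We get
\[
n^{D/2}\mu\big(F_n=g\,r(c)\big)=[G:\Gamma]^{-1}p_1(\delta_{1/\sqrt n}g)+o(1),
\]
uniformly in $g\in\Gamma$.
\end{remark}

\section{Computation of the hitting probabilities}\label{sec:hitting}

We prove Theorem~\ref{thm:hitting}. The idea is that a transition between distant sites consists of an escape from the first site, a long journey, and a first arrival at the second site. The local limit theorem makes these three stages independent.

\begin{proof}[Proof of Theorem~\ref{thm:hitting}]
Since $D\ge3$, Lemma~\ref{lem:tail} gives
\begin{equation}\label{eq:green}
\mathcal G(g):=\sum_{n\ge1}\mu(F_n=g)\le C(1+\|g\|)^{2-D}.
\end{equation}
If $\gamma$ were $0$, almost every point of $A\times\{e\}$ would come back infinitely often, contradicting $\mathcal G(e)<\infty$. So $\gamma>0$. By~\eqref{eq:green}, the probability of ever visiting another site is $O(t^{2-D})$. Hence $P_{t,ii}\to1-\gamma$.

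Let $i\ne j$ and $g:=\sigma_t(i)^{-1}\sigma_t(j)$. Then $\delta_{1/t}g\to z:=\sigma(i)^{-1}\circ\sigma(j)\ne0$.

\smallskip\noindent\textbf{Truncation.} For $K\ge1$, set
\[
M_K:=\sum_{n>K}\mu\big(F_n=g,\ \ F_k\ne e\text{ and }F_{n-k}\ne g\text{ for }1\le k\le K\big).
\]
The transitions which take at most $K$ steps have probability $o(t^{2-D})$, by the moment assumption. All other transitions from $i$ to $j$ are counted in $M_K$. A path counted in $M_K$ which is not such a transition does one of three things before time $n$:
\begin{itemize}
\item it returns to $e$ after time $K$;
\item it visits $g$ before time $n-K$;
\item it visits a third site.
\end{itemize}
By~\eqref{eq:quasi} and~\eqref{eq:green}, each of the first two cases contributes at most $C\mathcal G(g)\sum_{k>K}\mu(F_k=e)$. The third contributes $O(t^{2(2-D)})$. Thus
\begin{equation}\label{eq:truncation}
\limsup_{t\to\infty}t^{D-2}|P_{t,ij}-M_K|\le CK^{1-D/2}.
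\end{equation}

\smallskip\noindent\textbf{Main contribution.} Let $E_K:=\{F_k\ne e\text{ for }1\le k\le K\}$. Its indicator is Lipschitz. Let $W_K$ be the set of words of length $K$ with no nonempty suffix of value $e$. Then
\[
M_K=\sum_{w\in W_K}\sum_{n\ge1}\mu\big(E_K\cap\{F_n=gF(w)^{-1}\}\cap T^{-n}[w]\big).
\]
Fix $w$ and write $n=ut^2$. Theorem~\ref{thm:full} gives the limit of each term, and Lemma~\ref{lem:tail} dominates the resulting Riemann sum. So $t^{D-2}$ times the sum over $n$ converges to
\[
\mu(E_K)\mu[w]\int_0^\infty u^{-D/2}p_1(\delta_{1/\sqrt u}z)\dd u=\mu(E_K)\mu[w]\,\mathfrak g(z).
\]
We may sum this limit over $w$. Indeed, the sum over $n$ is at most $C\mu[w]\mathcal G(gF(w)^{-1})$. This is $O(\mu[w]t^{2-D})$ when $\|F(w)\|\le ct$, and the remaining words have total measure $o(t^{2-D})$.

Finally, let $r_K$ be the cardinality of $\{e,F_1,\dots,F_K\}$. Then $r_K-r_{K-1}$ is the indicator of $\bigcup_{w\in W_K}[w]$, and $r_K-r_{K-1}\circ T$ is the indicator of $E_K$. So $\sum_{w\in W_K}\mu[w]=\mu(E_K)$, and
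\[
t^{D-2}M_K\longrightarrow\mu(E_K)^2\,\mathfrak g(z).
\]
Let $K\to\infty$ in~\eqref{eq:truncation}, and note that $\mu(E_K)\to\gamma$.
\end{proof}

\section{Closed geodesics}\label{sec:geodesics}

We now prove Theorem~\ref{thm:geodesics}. For the universal cover $\pi(L)=0$, and $G$ has exponential growth, so we exclude this case.

\subsection{Coding}

We use Bowen's symbolic dynamics~\cite{Bow,PP}, with rectangles small enough to be lifted to the cover. The following facts are standard; see~\cite{DS16} for the group extension.
\begin{itemize}
\item The geodesic flow is coded by a suspension over an irreducible shift on a finite alphabet. The roof $\tau>0$ may be taken to depend only on the future, and is Lipschitz for a suitable $\theta$.
\item Primitive periodic orbits of the shift correspond to primitive closed geodesics of length $\tau_n(x)$. The exceptions of length at most $L$ number $O(e^{h'L})$ for some $h'<h$.
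\item After recoding, there is a function $F$ of the first letter such that the Frobenius class of the geodesic is the conjugacy class of $F_n(x)$.
\item The measure of maximal entropy of the flow comes from the equilibrium state $\mu$ of $-h\tau$. This measure is Gibbs-Markov, and $J_n(x)=e^{-h\tau_n(x)}$ whenever $T^nx=x$.
\end{itemize}

\begin{lemma}\label{lem:coding}
The coding can be chosen so that Hypotheses~\ref{hyp:mixing} and~\ref{hyp:roof} hold. If $G$ is nilpotent and torsion-free, Hypothesis~\ref{hyp:centred} holds too.
\end{lemma}

\begin{proof}
\textbf{Mixing.} A nontrivial normal subgroup of $\pi_1(M)$ has full limit set, so the lifted flow is topologically transitive~\cite{Eb}. Rectangles have nonempty interior in their sections. Hence any two lifted rectangles are joined by an orbit avoiding the boundaries, and the extension is irreducible.

By irreducibility, there are two loops $u,v$ of value $e$ at the same letter which are not powers of a common word. By the Lyndon-Sch\"utzenberger theorem, $u^2v^2$ and $u^3v^2$ are primitive. They give two distinct periodic orbits of value $e$, with least periods $n_1$ and $n_2$.

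After a higher block recoding, some letter $a$ occurs exactly once in the first orbit and not in the second. Replace $a$ by a string of $j+1$ new letters. Share the roof equally between them, and put the jump $F(a)$ on the last one. This does not change the flow or its lift. The two periods become $n_1+j$ and $n_2$, which are coprime for a suitable $j$. The graph of the extension is now irreducible and aperiodic, which is Hypothesis~\ref{hyp:mixing}.

\smallskip\noindent\textbf{Non-lattice roof.} Let $x,x'$ have the same first letter, and let $a,b$ be two pasts for this letter. Write $a^k$ for the last $k$ letters of $a$. The quantity
\[
\Theta:=\lim_{k\to\infty}\big(\tau_k(a^kx)-\tau_k(a^kx')-\tau_k(b^kx)+\tau_k(b^kx')\big)
\]
is, up to sign, the temporal distance of the corresponding stable-unstable quadrilateral. The temporal distance is continuous and vanishes on degenerate quadrilaterals. As the flow is contact, it does not vanish identically near any point~\cite[Appendix~B]{Li}. So the values of $\Theta$ are dense in some interval.

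By Hypothesis~\ref{hyp:mixing}, we can choose words $u,u',v,v'$ of equal length and value $e$ such that:
\begin{itemize}
\item $u$ and $u'$ have a common prefix of length $k$, and end with $a^k$ and $b^k$ respectively;
\item $v$ and $v'$ begin with the first $k$ letters of $x$ and $x'$ respectively, and can be followed by $u$.
\end{itemize}
Let $\ell(w)$ be the sum of $\tau$ along the periodic word $w$. Then
\[
\ell(uv)-\ell(uv')-\ell(u'v)+\ell(u'v')=\Theta+O(\theta^k).
\]
If Hypothesis~\ref{hyp:roof} failed for some $s\ne0$, we would get $e^{is\Theta}=1$ for all values of $\Theta$. This is impossible.

\smallskip\noindent\textbf{Centring.} The vector $\bar\tau^{-1}\int F^{(1)}\dd\mu$ is the image in $N_1$ of the asymptotic cycle of the measure of maximal entropy. This measure is invariant under reversal of the velocity, so the cycle is zero~\cite{KS}. The moment condition holds because the alphabet is finite.
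\end{proof}

\subsection{Counting}

\begin{proof}[Proof of Theorem~\ref{thm:geodesics}]
Let $g$ be central, and let $\chi\ge0$ be continuous with compact support. Define
\[
Z_n(L):=\sum_{\substack{T^nx=x\\F_n(x)=g}}e^{-h\tau_n(x)}\chi(\tau_n(x)-L).
\]
Only values of $n$ comparable to $L$ contribute. Let $c$ range over the primitive closed geodesics of class $g$, with lengths $\ell(c)$. Non-primitive orbits and exceptions to the coding are exponentially negligible, so for some $\eta>0$
\begin{equation}\label{eq:orbits}
\sum_ce^{-h\ell(c)}\chi(\ell(c)-L)=\sum_n\frac{Z_n(L)}n+O(e^{-\eta L}).
\end{equation}

Fix a word $w$ of length $m\le n$. The set $[w]\cap T^{-n}[w]$ is partitioned by the cylinders $[x_0\cdots x_{n+m-1}]$, where $x\in[w]$ and $T^nx=x$. By~\eqref{eq:gibbs}, such a cylinder has measure $\mu[w]e^{-h\tau_n(x)}(1+O(\theta^m))$. On it, $F_n=F_n(x)$ and $\tau_n=\tau_n(x)+O(\theta^m)$. Let $\chi_m^-$ and $\chi_m^+$ be the infimum and supremum of $\chi$ over intervals of radius $C\theta^m$. Then $Z_n(L)$ lies between the two quantities
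\begin{equation}\label{eq:trace}
(1+O(\theta^m))\sum_{|w|=m}\frac1{\mu[w]}\int\one_{[w]}\cdot\one_{[w]}\circ T^n\cdot\one_{\{F_n=g\}}\,\chi^\pm_m(\tau_n-L)\dd\mu .
\end{equation}

\smallskip\noindent\textbf{Superpolynomial growth.} In this case~\eqref{eq:box} holds for every $D$, by~\cite{DW}. Taking $m=1$ in~\eqref{eq:trace}, we see that~\eqref{eq:orbits} is $O(L^{-K})$ for every $K$. Summing over intervals of length $1$ proves the second statement.

\smallskip\noindent\textbf{Torsion-free nilpotent groups.} Suppose that $(L-n\bar\tau)/\sqrt n\to t$. Apply Theorem~\ref{thm:full} to each term of~\eqref{eq:trace}, then let $m\to\infty$. We get
\[
n^{(D+1)/2}Z_n(L)\longrightarrow p'_1(0,t)\int_\R\chi .
\]
By Lemma~\ref{lem:tail}, the left-hand side is at most $C(1+|L-n\bar\tau|/\sqrt n)^{-2}$. The sum in~\eqref{eq:orbits} is thus a dominated Riemann sum in $t$, with mesh asymptotic to $\bar\tau(L/\bar\tau)^{-1/2}$. Therefore
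\[
L^{1+D/2}\sum_ce^{-h\ell(c)}\chi(\ell(c)-L)\longrightarrow c_0\int_\R\chi,\qquad c_0:=\bar\tau^{D/2}\int_\R p_1'(0,t)\dd t\in(0,\infty).
\]
By approximation from above and below, this holds for $\chi(r)=e^{hr}\one_{(-1,0]}(r)$. Summing over intervals of length $1$ shows that the number of geodesics of class $g$ and length at most $L$ is asymptotic to $(c_0/h)e^{hL}L^{-1-D/2}$. The constant does not depend on $g$.

\smallskip\noindent\textbf{Groups of polynomial growth.} Let $\Gamma$ be a torsion-free nilpotent normal subgroup of finite index in $G$, and $M'$ the corresponding finite cover of $M$. It has the same entropy $h$. Each geodesic counted by $\pi(L)$ lifts to $[G:\Gamma]$ primitive closed geodesics of $M'$, with the same length and trivial class in $\Gamma$. Any other such geodesic of $M'$ covers a closed geodesic of $M$ of length at most $L/2$, and these are negligible. The previous case, applied to $M'$, concludes the proof.
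\end{proof}

\appendix
\section{Gibbs-Markov maps}

\begin{lemma}\label{lem:gm}
Estimates~\eqref{eq:gibbs} and~\eqref{eq:quasi} hold. There is a finite set $B\subset\alpha$ such that every letter can be preceded by a letter of $B$ and followed by a letter of $B$.
\end{lemma}

\begin{proof}
Summing the distortion bound along $w$ gives $|\log J_n(wx)-\log J_n(wx')|\le Cd(x,x')$. Let $b$ be the last letter of $w$. Then
\[
\mu[w]=\int_{T[b]}J_n(wx)\dd\mu(x),\qquad\mu[ww']=\int_{[w']}J_n(wx)\dd\mu(x).
\]
Since $\mu(T[b])$ is bounded below, \eqref{eq:gibbs} and~\eqref{eq:quasi} follow.

The letters which can follow a given letter have total measure at least $\inf_a\mu(T[a])$. Those which can precede it have total measure at least $C^{-1}$, because $\sum_{Ty=x}J(y)=1$. So any finite set $B$ of measure close enough to $1$ is suitable.
\end{proof}

The next statement is classical~\cite[Section~1]{AD}. Its topological mixing assumption follows from Hypothesis~\ref{hyp:mixing}.

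\begin{lemma}\label{lem:gap}
Assume that $T$ is topologically mixing. Let $f:A\to\R$ satisfy
\[
\sum_a\mu[a]\Big(\sup_{[a]}|f|+\operatorname{Lip}(f_{|[a]})\Big)<\infty .
\]
Then $\Lcal f$ is bounded and Lipschitz, and $\Lcal^nf$ converges to $\int f\dd\mu$ exponentially fast in Lipschitz norm.
\end{lemma}

\end{document}
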